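\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\bE}{\mathbb E}\newcommand{\bP}{\mathbb P}
\newcommand{\bR}{\mathbb R}\newcommand{\bZ}{\mathbb Z}
\newcommand{\fP}{\mathfrak P}\newcommand{\fU}{\mathfrak U}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}\newcommand{\cL}{\mathcal L}
\newcommand{\one}{\mathbf 1}\newcommand{\ri}{\mathrm i}\newcommand{\rd}{\mathrm d}
\newcommand{\del}{\partial}
\DeclareMathOperator{\cov}{Cov}\DeclareMathOperator{\var}{Var}\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

\title{Height Fluctuations of Random Lozenge Tilings Through Monomer Pairs}
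\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
In this paper we give a short proof that the centered height function of a uniformly random lozenge tiling of a polygon converges to the Gaussian Free Field predicted by Kenyon and Okounkov. The proof covers every polygon whose sides run cyclically through the three lattice directions, including those with one horizontal upper boundary edge in Huang's theorem. It needs no loop equations and no asymptotic analysis at the arctic curve. The main observation is that the partition function with two monomers provides a gauge in which the inverse Kasteleyn matrix is bounded.
\end{abstract}

\section{Introduction}

The dimer model concerns random perfect matchings of a graph. Kasteleyn \cite{Kas} and Temperley--Fisher \cite{TF} showed how to count matchings of planar lattices by determinants. On the honeycomb lattice a matching is a lozenge tiling, and it is encoded by a height function. The fluctuations of this random surface are expected to be Gaussian and conformally invariant; see \cite{Gor} for an account of the subject.

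We draw the triangular lattice on $\bZ^2$, with edges in the directions $\iota=(1,0)$, $e_1=(0,1)$ and $e_2=(1,1)$, and we put $e_0=0$. For $y=(x,t)$, the edge from $y$ to $y+\iota$ has a white triangle $w(y)$ above it and a black triangle $b(y)$ below it. A lozenge of type $j$ is the union of $w(y)$ and $b(y+e_j)$, and $\one_j(y)$ is the indicator that it belongs to the tiling. The height function is determined, up to a deterministic constant, by
\begin{equation}\label{e:H}
H(y+\iota)-H(y)=1-\one_0(y),\qquad H(y+\iota)-H(y+e_2)=\one_2(y),
\end{equation}
and is interpolated linearly.

Let $\fP$ be a simple polygon with $3d$ sides whose slopes are $0,1,\infty$ in cyclic order. We let $n\to\infty$ through values for which $n\fP$ is a tileable lattice polygon. For a uniform tiling of $n\fP$, the function $H(nz)/n$ converges to a limit shape $h^*$. All three lozenges have positive density in the liquid region $\Omega$, which carries a natural complex structure (Section \ref{s:VP}). Kenyon and Okounkov \cite{KO} predicted the following.

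\begin{theorem}\label{t:main}
Let $\mathrm{GFF}$ be the Gaussian Free Field on $\Omega$ with zero boundary condition, for the complex structure given by the complex slope. Then
\[
\sqrt\pi\,\big(H(nz)-\bE[H(nz)]\big)\longrightarrow \mathrm{GFF}
\]
as random distributions. More precisely, with both sides extended by zero, the convergence holds in law in the Sobolev space of order $-s$ on $\bR^2$, for every $s>1$.
\end{theorem}

Huang \cite[Theorem 1.1]{H20} obtained this convergence when $\fP$ has exactly one horizontal upper boundary edge. His argument combines dynamical loop equations, the Rauch variational formula and a Feynman--Kac expansion of the partition function. The recent monograph \cite{H26} treats general $\fP$, assuming that $\Omega$ is connected and that no interior height is forced. It approximates the inverse Kasteleyn matrix throughout the polygon, by patching contour integrals for the liquid, frozen, arctic, tangency and cusp regimes. These two works are the closest to ours. We use neither and need none of their extra assumptions. On the other hand, we do not recover the kernel asymptotics of \cite{H26} near the arctic curve.

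Other approaches apply to special domains. Domains without frozen regions have been treated by discrete complex analysis and spanning trees \cite{Ken08,BLR}, and trapezoids by exact kernels and Schur generating functions \cite{Pet,BG}. Gluings of trapezoids have been treated by discrete log-gases \cite{BGG}, and the hexagon by t-embeddings \cite{CLR,BNR}.

Our proof derives a boundary value problem for $u(y)=\cov(H(y),\Phi)$, where $\Phi$ is the complex exponential of a linear statistic. It has three parts.
\begin{enumerate}
\item Resampling one row and applying the FKG inequality bounds $u(y)$ in terms of the probability of the rarest lozenge at $y$. This is all that we need at the boundary of $\Omega$.
\item Let $m(b,w)$ be the number of tilings with the triangles $b,w$ removed, divided by the number of tilings. Switching one path shows that the inverse Kasteleyn matrix is bounded in the gauge $S=\log m(\cdot,o)$, for any fixed $o$. Jensen's formula then shows that $S$ is almost harmonic, and so is quadratic up to $O(\log n)$ on discs somewhat larger than $\sqrt n$.
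\item In this gauge we can compare the local statistics for different boundary conditions on such a disc, to precision $o(1/n)$. This turns the resampling identity into the Poisson equation for $u$.
\end{enumerate}

Several ideas are borrowed. The first part rests on the tower moves of Luby, Randall and Sinclair \cite{LRS} and on Wilson's observation \cite{Wil} that they make the row sums follow a heat equation. Row resampling appears in \cite{CMT}, and the gradient structure of this dynamics was studied by Laslier and Toninelli \cite{LT}. The use of FKG to dominate covariances is Newman's \cite{New}. Path switching is classical; compare \cite{Kuo}. Slowly varying complex gauges go back to \cite{Ken08}, and the improvement of flatness follows the pattern of \cite{Sav}. The third part is a Boltzmann--Gibbs principle in the sense of \cite{KL}, used as in Stein's method. On the way we obtain the convergence of local statistics, which is a theorem of Aggarwal \cite{Agg} that we do not use.

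Section \ref{s:VP} states the known facts about the limit shape, and Section \ref{s:K} collects properties of the Kasteleyn matrix. Section \ref{s:RW} carries out the first part, Sections \ref{s:gauge} and \ref{s:reg} the second, and Sections \ref{s:loc} and \ref{s:GFF} the third.

\paragraph{Notations}
The letters $C,c$ denote large and small positive constants that do not depend on $n$ or on the lattice point considered. We write $B_\rho(y)$ for the disc of radius $\rho$ about $y$, and $B_\rho=B_\rho(0)$. Functions on $\bZ^2$ are extended to $\bR^2$ as step functions unless stated otherwise. We write $b\sim w$ for adjacent triangles.

\section{Variational Principle and Complex Slope}\label{s:VP}

In this section we recall what is known about the limit shape, and define the limiting field. A Lipschitz function $h$ has densities and entropy
\[
p_0=1-h_x,\quad p_1=h_x+h_t,\quad p_2=-h_t,\qquad
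\sigma(p)=-\frac1\pi\sum_j\int_0^{\pi p_j}\log(2\sin\theta)\,\rd\theta .
\]

\begin{theorem}[\cite{CKP}; see \cite{Gor} for lozenges]\label{t:CKP}
\textup{(i)} $H(nz)/n$ converges uniformly in probability to the unique maximizer $h^*$ of $\int_\fP\sigma$ among functions with nonnegative densities and the given boundary values.

\textup{(ii)} Let all $p_j>0$. Suppose that heights on the boundary of a square of side $N$ extend to a height function, and are within $o(N)$ of an affine function with densities $p$. Then they have $\exp(N^2\sigma(p)+o(N^2))$ extensions.
\end{theorem}

From now on $p_j(z)$ are the densities of $h^*$. The liquid region $\Omega$ is the set of interior points of $\fP$ at which $h^*$ is differentiable and all $p_j>0$. Thus $\min_jp_j=0$ almost everywhere in $\fP\setminus\Omega$. The complex slope $f(z)$ is the point of the lower half plane with $\arg f=-\pi(1-p_0)$ and $\arg(1+f)=-\pi p_2$.

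\begin{theorem}[\cite{KO,DS,ADPZ}]\label{t:shape}
The set $\Omega$ is open, $h^*$ is smooth on it, and $\del_t\log f+\del_x\log(1+f)=0$ there. The boundary of $\Omega$ is frozen: $\min_jp_j(z)\to0$ as $z\in\Omega$ tends to $\del\Omega$.
\end{theorem}

This description of the limit shape also underlies \cite{H20,H26}. By the real part of the equation, there is locally a smooth function $s^*$ with
\[
\nabla s^*=(\log|f|,-\log|1+f|).
\]
The right side is a diffeomorphism from the lower half plane of $f$ onto an open set.

Put $v=f/(1+f)=a-\ri\beta$, so that $\beta>0$ and $v_t+vv_x=0$. The complex structure on $\Omega$ is the one whose holomorphic functions are annihilated by $\del_t+v\del_x$. Its Dirichlet energy is $\int|u_t+vu_x|^2/\beta=-\int u\cL u$, where
\[
\cL u=\del_t\frac{u_t+au_x}{\beta}+\del_x\frac{au_t+|v|^2u_x}{\beta}.
\]
Using $a_t+aa_x=\beta\beta_x$ and $\beta_t+(a\beta)_x=0$, we get
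\begin{equation}\label{e:L}
\beta\,\cL u=u_{tt}+\del_x\big(|v|^2u_x+2au_t\big).
\end{equation}
For $\varphi\in C_c^\infty(\Omega)$, the Green potential $\cG\varphi$ is the limit of the solutions of $-\cL u=\varphi$ with zero boundary values on smooth subdomains exhausting $\Omega$. The Gaussian Free Field is the centered Gaussian field with $\var\langle\mathrm{GFF},\varphi\rangle=\int\varphi\,\cG\varphi$.

\section{Kasteleyn Matrix}\label{s:K}

In this section we recall Kasteleyn's formulas and approximate solutions of the Kasteleyn equation by polynomials. A \emph{region} is a finite tileable union of triangles without holes. Let $Z$ be its number of tilings, and $Z(B,W)$ the number after removing sets $B,W$ of black and white triangles. Put $m(b,w)=Z(\{b\},\{w\})/Z$.

The Kasteleyn matrix $K(w,b)$ is $-1$ on lozenges of type $0$ and $1$ on the other two types, so that
\[
(KF)(y)=F(y+e_1)+F(y+e_2)-F(y).
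\]
Let $G$ be its inverse on the region, and write $G(y,y')=G(b(y),w(y'))$. For disjoint lozenges $e=(w,b)$ and $e'=(w',b')$, Kasteleyn's theorem gives \cite{Ken97}
\begin{equation}\label{e:kast}
\begin{gathered}
|G|\le m,\qquad \bP(e)=m(b,w)=K(w,b)G(b,w),\\
\cov(\one_e,\one_{e'})=-K(w,b)K(w',b')G(b,w')G(b',w).
\end{gathered}
\end{equation}
A vertex is \emph{interior} if its six triangles lie in the region. If $b,w$ are opposite triangles at an interior vertex, then $|G(b,w)|=m(b,w)$, because joining them by an edge of the right sign preserves the Kasteleyn condition. For the pair directly above and below $y$ that sign is $+$, so
\begin{equation}\label{e:mu}
\mu(y):=m\big(b(y+e_1),w(y-e_2)\big)=G(y+e_1,y-e_2).
\end{equation}

For the rest of this section $f$ ranges over a compact subset of the lower half plane, and $v=f/(1+f)$. Define
\[
E_\xi(y)=\xi^x(1+\xi)^{-t},\qquad E=E_f,\qquad \zeta(y)=x-vt,\qquad (XF)(y)=xF(y)-tF(y+e_2).
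\]
Then $KE_\xi=0$. For small $\lambda$ we have $E_{fe^\lambda}=E\,e^{\lambda\zeta-t\phi(\lambda)}$, with $\phi$ analytic and $\phi(\lambda)=O(\lambda^2)$. Since $XE_{fe^\lambda}=\del_\lambda E_{fe^\lambda}$, every polynomial $P$ satisfies
\begin{equation}\label{e:Pt}
P(X)E=E\cdot P_t(\zeta),\qquad P_t:=e^{-t\phi(\del)}P .
\end{equation}
The Green function of the whole plane \cite{Ken02} is
\[
G_f(y)=\frac1{2\pi\ri}\int_f^{\bar f}E_\xi(y)\frac{\rd\xi}{\xi},
\]
where the path crosses $(0,\infty)$ if $t\ge1$ and $(-\infty,0)$ if $t\le0$. Direct computation gives
\begin{equation}\label{e:Gf}
KG_f=\delta_0,\qquad XG_f=\Re(\ri E/\pi),\qquad G_f(0)=-\frac{\pi+\arg f}{\pi},\qquad G_f(e_1+e_2)=-\frac{\Im v}{\pi}.
\end{equation}

\begin{lemma}\label{l:poly}
\textup{(i)} $G_f(y)=\Re\big(\ri E(y)/\pi\zeta(y)\big)+O(|E(y)|/|y|^2)$.

\textup{(ii)} Let $F$ be real, with $KF=0$ and $|F|\le|E|$ on $B_\rho$, and let $D\le c\rho$. There is a polynomial $A$ of degree at most $D$ such that on $B_{c\rho}$
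\[
|A(\zeta)|\le C,\qquad |F-\Re A(X)E|\le Ce^{-D}|E| .
\]
\end{lemma}

\begin{proof}
If $|t|\ge c|y|$, take the path along the circle $|\xi|=|f|$. If $|x|\ge c|y|$, take it along $|1+\xi|=|1+f|$, through the rightmost point for $x>0$ and the leftmost point for $x<0$. No pole is crossed, even if the deformation passes through $\infty$. In each case $|E_\xi(y)|$ decreases from $f$ to the real axis. The two circles are transversal at $f$, so there is a short arc $\gamma$ starting at $\lambda=0$ with
\[
G_f(y)=\frac1\pi\Im\int_\gamma E_{fe^\lambda}(y)\,\rd\lambda+O(e^{-c|y|}|E(y)|),\qquad
|E_{fe^\lambda}(y)|\le e^{-c|\lambda||y|}|E(y)|\ \text{ on }\gamma .
\]
The same arc serves for all points within $c|y|$ of $y$. Laplace's method at the endpoint gives (i).

For (ii), let $F^\del=K(F\one_{B_{\rho/2}})$. It is supported on $O(\rho)$ points near the circle, is bounded by $C|E|$, and gives Cauchy's formula
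\begin{equation}\label{e:cauchy}
F(y)=\sum_{y'}G_f(y-y')F^\del(y'),\qquad y\in B_{\rho/2}.
\end{equation}
Insert the integral over $\gamma$, write $E_{fe^\lambda}(y-y')=E_{fe^\lambda}(y)E_{fe^\lambda}(-y')$, and replace $E_{fe^\lambda}(y)$ by its Taylor polynomial $\sum_{j\le D}\lambda^jX^jE(y)/j!$. Cauchy's estimate on the circle of radius $3|\lambda|$ bounds the remainder by $3^{-D}e^{C|\lambda||y|}|E(y)|$. For $|y|\le c\rho$, the factor $e^{C|\lambda||y|}$ is absorbed by the decay $e^{-c\rho|\lambda|}$ of $E_{fe^\lambda}(-y')/E(-y')$. So each $y'$ contributes $O(1/\rho)$ to $A(\zeta)$ and $O(e^{-D}|E|/\rho)$ to the error.
\end{proof}

\section{Random Walk Representation}\label{s:RW}

The lozenges of types $1$ and $2$ form nonintersecting Bernoulli walks. In this section we resample their positions at a single time, in an arbitrary region of diameter $N$. Heights at noninterior vertices are deterministic. The height functions form a distributive lattice, so increasing functions of $H$ are nonnegatively correlated \cite{FKG}.

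Condition on all heights outside row $t$. An interior vertex $y$ of that row satisfies
\[
H(y)\in[H(y+e_1),H(y+e_2)]\cap[H(y-e_2),H(y-e_1)],
\]
and both intervals have length $0$ or $1$. We call $y$ \emph{free} if they are the same interval of length $1$. It is then \emph{low} or \emph{high}. All other heights in the row are determined.

In a maximal interval of free vertices, the high vertices must lie to the left of the low ones. The only other constraint comes from a noninterior neighbor. On the left it may force the whole interval to be low, and on the right it may force it to be high. We call the vertices of such an interval \emph{stuck}, and we call the other maximal intervals \emph{runs}.

Runs are conditionally independent. In a run with vertices $1,\dots,\ell$, the number $J$ of high vertices is uniform on $\{0,\dots,\ell\}$. Put $\tau=i(\ell+1-i)/(\ell+1)$ at its $i$th vertex, and $\tau=0$ outside runs. Define
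\[
\alpha(y)=H(y+e_2)+H(y-e_1)-H(y+\iota)-H(y).
\]
If $y$ and $y+\iota$ are interior, then $\alpha(y)=\one\{y\text{ is low}\}-\one\{y+\iota\text{ is high}\}$. So on the edge from vertex $j$ to vertex $j+1$ of a run, $0\le j\le\ell$, we have $\alpha=\sgn(j-J)$. Averaging over $J$ gives
\begin{equation}\label{e:run}
\bE\sgn(j-J)=\tau(j)-\tau(j+1),\qquad
c_{ij}:=-\cov\big(\sgn(j-J),\one_{J\ge i}\big)\ge0,\qquad \sum_jc_{ij}=\tau(i).
\end{equation}

\begin{lemma}\label{l:tau}
For interior $y$, we have $\bE\tau(y)\le\mu(y)\le\bE\tau(y)+N\,\bP(y\text{ is stuck})$.
\end{lemma}

\begin{proof}
Removing the two triangles in \eqref{e:mu} splits $y$ into a left and a right copy. Follow the heights around the removed triangles. A tiling of what remains is exactly a height function in which $y$ is free, its left copy is low and its right copy is high.

Fix the heights outside the free interval containing $y$. If $y$ is the $i$th vertex of a run, there are $i(\ell+1-i)$ such configurations, against $\ell+1$ tilings. If it is stuck, there are at most $N$, against one tiling. An interval cannot be forced from both sides, since its two neighbors would then violate the Lipschitz condition in a tileable region.
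\end{proof}

For interior $y$, let $\kappa(y)$ be the minimum of $\sqrt{\bP(e)}$ over the six lozenges $e$ made of two triangles at $y$. Put $\kappa=0$ at other vertices.

\begin{proposition}\label{p:cov}
We have $\cov(H(y),H(y'))\ge0$ and $\sum_{y'}\cov(H(y),H(y'))\le CN^2\kappa(y)$.
\end{proposition}

\begin{proof}
The first claim is the FKG inequality. Let $R_t$ be the sum of the interior heights in row $t$. Let $A_t$ be the sum of $\alpha$ over the horizontal edges of row $t$ whose two triangles lie in the region. In $A_t$, each interior height of row $t$ has coefficient $-2$, and each height of rows $t\pm1$ has coefficient $0$ or $1$. Hence $R_{t+1}+R_{t-1}-2R_t-A_t$ is increasing.

Consider a chain of such edges between consecutive noninterior vertices $(x_L,t)$ and $(x_R,t)$, and the events
\begin{align*}
\min\{H(x,t-1),H(x+1,t+1)\}&>H(x_L,t)+x-x_L, &&x_L\le x<x_R,\\
\max\{H(x,t+1),H(x-1,t-1)\}&<H(x_R,t)+x-x_R, &&x_L<x\le x_R .
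\end{align*}
For interior $x$ they say that $x$ is stuck low and stuck high, respectively. At $x_L$ and $x_R$ they say that $\alpha=1$ on the first edge and $\alpha=-1$ on the last. The first event is increasing and the second is decreasing. Therefore $A_t-\sum_{\rm runs}(\ell-2J)$ is increasing too.

The sum over runs has conditional mean zero. Let $y$ be an interior vertex in row $t_0$, and put $g(t)=\cov(R_t,H(y))$. By FKG, \eqref{e:run} and Lemma \ref{l:tau},
\[
g(t+1)+g(t-1)-2g(t)\ge-\one_{t=t_0}\,\bE\tau(y)\ge-\one_{t=t_0}\,\mu(y).
\]
As $g$ vanishes outside an interval of length $N$, this gives $\sum_tg(t)\le CN^2\mu(y)$.

By lattice symmetry, $\mu(y)$ may be replaced by the value of $m$ on any of the three opposite pairs at $y$. If $e,e'$ are opposite lozenges at $y$, then by \eqref{e:kast} the product of two of these values equals $|\cov(\one_e,\one_{e'})|\le\bP(e)$. So the smallest value is at most $\kappa(y)$.
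\end{proof}

\section{The Monomer Gauge}\label{s:gauge}

In this section we construct a gauge in which $G$ is bounded, and find its leading order. In Sections \ref{s:gauge}--\ref{s:loc} the region is $n\fP$. We work in $n\fU$, where $\fU$ is a sufficiently small disc about an arbitrary point of $\Omega$, and we shrink $\fU$ when needed.

\begin{lemma}\label{l:switch}
If $b'\sim w$, then $m(b,w)\,m(b',o)\le2m(b,o)$ for every black $b$ and white $o$. Moreover, $Z(B,W)/Z\le\sum_\pi\prod_{b\in B}m(b,\pi(b))$, where $\pi$ runs over the bijections from $B$ to $W$.
\end{lemma}

\begin{proof}
If $b=b'$ or $w=o$, the first claim follows from $m(b',w)\le1$. Otherwise, superpose a matching that misses $b,w$ and one that misses $b',o$. By parity, the alternating path from $b'$ ends at $o$ or at $b$. Exchange the two matchings along this path, and add the edge $b'w$ to the first one. We obtain a perfect matching and a matching that misses $b,o$. In each of the two cases the operation is injective.

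For the second claim, superpose a matching that misses $B,W$ and a perfect matching. The path from a given $b\in B$ ends at some $w\in W$. Exchanging along it gives $Z(B,W)\le\sum_wm(b,w)Z(B\setminus b,W\setminus w)$, and we use induction.
\end{proof}

\begin{lemma}\label{l:lip}
Uniformly for $y,y'\in n\fU$, we have $\log m(b(y),w(y'))\ge-C|y-y'|-o(n)$.
\end{lemma}

\begin{proof}
In a tiling, draw an arrow from the lozenge containing $w(y)$ to the one containing $b(y+e_j)$, for both indices $j$ other than its type. The arrows with a given $j$ form \emph{tracks}. These are the level lines of $H$, $H-x$ and $H-x+t$, for $j=0,1,2$ respectively. Each step of a track is $e_j-e_i$ with $i\ne j$.

With probability at least $1/2$, the function $H/n$ is within $o(1)$ of $h^*$. The tracks then follow the integral curves of the vector fields $d_j=e_j-\sum_ip_ie_i$, up to $o(n)$ and with speed bounded below. These fields are pairwise transversal and satisfy $\sum_jp_jd_j=0$, so they span the plane positively.

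Fix $\varepsilon>0$. We can therefore join $y/n$ to $y'/n$ by five forward arcs of these fields, of lengths between $\varepsilon$ and $C(|y-y'|/n+\varepsilon)$, with consecutive arcs from different fields. The first and last fields can be prescribed. Shadow the arcs by tracks, taking the first through $b(y)$ and the last through $w(y')$. Consecutive tracks cross, so they share a lozenge. After erasing loops we have a chain of at most $L=C(|y-y'|+\varepsilon n)$ arrows from the lozenge of $b(y)$ to that of $w(y')$.

Rematching along the chain gives a tiling that misses $b(y)$ and $w(y')$. Each such tiling arises at most $C^L$ times, so $m(b(y),w(y'))\ge C^{-L}/2$.
\end{proof}

Fix a white triangle $o$ in $n\fU$, and define
\[
S(b)=\log m(b,o),\qquad S(w)=\max_{b\sim w}S(b),\qquad S(y)=S(b(y)).
\]
These are finite by Lemma \ref{l:lip}. Lemma \ref{l:switch} gives the basic bound
\begin{equation}\label{e:gauge}
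|G(b,w)|\le m(b,w)\le2e^{S(b)-S(w)},\qquad\text{and so}\qquad m(b(y),w(y'))\le2e^{S(y)-S(y')}.
\end{equation}

\begin{proposition}\label{p:lim}
Up to additive constants, $S(nz)/n$ converges to $s^*(z)$ uniformly on $\fU$.
\end{proposition}

\begin{proof}
By Lemma \ref{l:lip} and \eqref{e:gauge}, $|S(y)-S(y')|\le C|y-y'|+o(n)$. So every subsequence has a further subsequence that converges uniformly, up to constants, to a Lipschitz function $s$. It suffices to show that $\nabla s=\nabla s^*$ at each point $z$ where $s$ is differentiable. Write $p^*=p(z)$ and $q_j=\nabla s(z)\cdot e_j$.

Let $\Lambda$ be a square of side $N$ about $nz$, where $N/n\to0$ slowly. On $\Lambda$, the function $S$ is within $o(N)$ of an affine function with gradient $\nabla s(z)$. For at least half of the tilings, $H$ is within $o(N)$ of an affine function with densities $p^*$. From each of these tilings delete the lozenges contained in $\Lambda$. By Theorem \ref{t:CKP}(ii), this leaves at least $Z\exp(-N^2\sigma(p^*)-o(N^2))$ distinct outer configurations.

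Now take any positive densities $p$. A square slightly smaller than $\Lambda$ can be filled, apart from triangles on its boundary, in $\exp(N^2\sigma(p)+o(N^2))$ ways with $N^2p_j+o(N^2)$ lozenges of type $j$. Each combination of an outer configuration and a filling misses sets $B,W$ of $O(N)$ triangles near $\del\Lambda$. There are $e^{O(N)}$ possible pairs of sets. Summing the affine approximation of $S$ over the deleted and the inserted lozenges gives
\[
\sum_{b(y)\in B}S(y)-\sum_{w(y)\in W}S(y)=N^2\sum_jq_j(p_j^*-p_j)+o(N^2).
\]
By Lemma \ref{l:switch} and \eqref{e:gauge}, $Z(B,W)/Z$ is at most $e^{O(N\log N)}$ times the exponential of this quantity. Comparing the two counts,
\[
\sigma(p)+q\cdot p\le\sigma(p^*)+q\cdot p^*\qquad\text{for all }p .
\]
Hence $e^{q_j}$ is proportional to $\sin\pi p_j^*$. By the law of sines in the triangle with vertices $-1,0,f$, these are in the ratio $|1+f|:1:|f|$. Since $q_0=0$, this says $\nabla s=\nabla s^*$.
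\end{proof}

\section{Regularity of the Gauge}\label{s:reg}

In this section we improve the error $o(n)$ in Proposition \ref{p:lim} to $O(\log n)$ on mesoscopic discs. The reason is simple. The function $\log|G(y,y')|$ is almost subharmonic in each variable, and it is bounded above by $S(y)-S(y')+\log2$. So $S$ is almost subharmonic and almost superharmonic. We begin with a classical fact about polynomials.

\begin{lemma}\label{l:cartan}
Let $Q\neq0$ be a polynomial of degree at most $D$, and let $\nu>0$. For all real $x$ outside a set of measure $CD/\nu$, we have $|Q^{(j)}(x)|\le(e\nu)^j|Q(x)|$ for every $j\geq 0$.
\end{lemma}

\begin{proof}
Form $\tilde Q$ by reflecting into the lower half plane the roots of $Q$ that lie in the upper one. Then $|\tilde Q(x)|=|Q(x)|$ and $|Q(x+u)|\le|\tilde Q(x+\Re u+\ri|u|)|$ for complex $u$. In the upper half plane, $\tilde Q'/\tilde Q$ is the Cauchy transform of a positive measure on $\bR$ of mass at most $D$. Its nontangential maximal function therefore exceeds $\nu/2$ on a set of measure at most $CD/\nu$, by the weak type $(1,1)$ inequality \cite[Chapters I and III]{Gar}. For the other $x$, integrating along a segment gives $|Q(x+u)|\le e^{\nu|u|}|Q(x)|$. Apply Cauchy's estimate with radius $j/\nu$.
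\end{proof}

We use the notation $f,E,\zeta$ of Section \ref{s:K}. Call $\omega$ a \emph{radial weight} if it is a function of $|\zeta|$, is supported in $B_{c\rho}$, and satisfies $0\le\omega\le\rho^{-2}$.

\begin{lemma}\label{l:jensen}
Let $\rho$ be large and $\log\rho\le k\le c\rho$. Let $F$ be real, with $KF=\delta_0$ and $|F|\le e^k|E|$ on $B_\rho$. Let $U\ge-k$ be a measurable function on $B_{\rho/2}$. Suppose that within a bounded distance of each point $y$ there are two neighboring lattice points at which $|XF|\le e^{U(y)}|E|$. Then every radial weight satisfies
\[
\int U\omega\ge-C\big(1+k^{4/3}\rho^{-1/3}\big).
\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{l:poly}(ii) to $F-G_f$ with $D=\lceil5k\rceil$, then apply $X$ and use \eqref{e:Gf}. With $P(\zeta)=\ri/\pi+\zeta A(\zeta)$, we obtain on $B_{c\rho}$
\[
XF=\Re\big(E\cdot P_t(\zeta)\big)+O(e^{-2k}|E|),\qquad |P(\zeta)|\le e^{3k},\qquad |P(0)|=1/\pi .
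\]
Let $\nu=(k/\rho)^{2/3}$. For a real point $y=(x,t')$ put $t=\lfloor t'\rfloor$ and $\zeta_0=x-vt$. Call $y$ good if Lemma \ref{l:cartan} applies at $x$ to the polynomial $P_t(\,\cdot-vt)$. The bad points have $\omega$-mass at most $Ck/(\rho\nu)$, and at those points $\log|P(\zeta)|\le U+4k$.

Let $y$ be good. By \eqref{e:Pt}, $P_{t_1}(\zeta_1)$ is the value at $\zeta_0$ of $\exp((\zeta_1-\zeta_0)\del-(t_1-t)\phi(\del))P_t$. Expanding in powers of $\del$ and using $\phi(\lambda)=O(\lambda^2)$,
\[
\left|\frac{P_{t_1}(\zeta_1)}{P_t(\zeta_0)}-1\right|\le\exp\big(C\nu|\zeta_1-\zeta_0|+C\nu^2|t_1-t|\big)-1 .
\]
At the two lattice points of the hypothesis, the right side is $O(\nu)$. The ratio of the values of $E$ at neighboring points is $f$, $1+f$, $v$ or an inverse of these, and so is uniformly nonreal. The two real parts therefore control the modulus, and $|P_t(\zeta_0)|\le Ce^{U(y)}$. Taking instead $t_1=0$ and $\zeta_1=\zeta(y)$ gives
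\[
\log|P(\zeta(y))|\le U(y)+C+C\rho\nu^2 .
\]
By Jensen's formula, $\int\log|P(\zeta)|\,\omega\ge-C$. Hence $\int U\omega\ge-C(1+\rho\nu^2+k^2/\rho\nu)$, which is the claim.
\end{proof}

\begin{proposition}\label{p:harm}
Let $\rho$ be large and $\log\rho\le k\le c\rho$. Suppose that $S-\log|E|$ is within $k$ of a constant on a disc of radius $2\rho$ in $n\fU$. Then on the concentric disc of radius $c\rho$, the function $S$ is within $C\mathsf e$ of a harmonic function of $\zeta$, where $\mathsf e=\log\rho+k^{4/3}\rho^{-1/3}$.
\end{proposition}

\begin{proof}
Call a lozenge $(w,b)$ heavy if its probability is at least $1/3$. By \eqref{e:gauge}, it then satisfies $S(b)\le S(w)\le S(b)+\log6$. Every triangle lies in a heavy lozenge. Every triangle also starts a path of two distinct edges whose second edge is heavy: take a first edge of probability at most $1/3$. Consequently, within a bounded distance of any black triangle $b$ there are
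\begin{enumerate}
\item[(a)] two white triangles with a common neighbor, at which $S\le S(b)+2\log6$;
\item[(b)] two black triangles with a common neighbor, at which $S\ge S(b)-\log6$.
\end{enumerate}
Let $V=S-\log|E|$. Let $y_0$ lie in the concentric disc of radius $\rho$, and put $\hat y=\lfloor y_0\rfloor$.

First take $F(y)=G(\hat y+y,\hat y)$. The two values of $F$ in $XF(y)$ sit at neighbors of $w(\hat y+y)$. So \eqref{e:gauge} gives $|XF(y)|\le C\rho\,e^{S(w(\hat y+y))-S(\hat y)}$. By (a), Lemma \ref{l:jensen} applies, with $3k$ in place of $k$, to
\[
U(y)=V(y_0+y)-V(y_0)+\log\rho+C .
\]
Next take $F(y)=G(\hat y,\hat y-y)$, which also solves $KF=\delta_0$. The two values in $XF(y)$ now sit at neighbors of $b(\hat y-y)$, so $|XF(y)|\le C\rho\,e^{S(\hat y)-S(\hat y-y)}$. By (b), the lemma applies to
\[
U(y)=V(y_0)-V(y_0-y)+\log\rho+C .
\]
Together, these give $|\int(V(y_0+y)-V(y_0))\,\omega(y)\,\rd y|\le C\mathsf e$ for every radial weight.

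Fix a smooth radial probability density $\omega$ at scale $c\rho$. Its Laplacian in $\zeta$ has integral zero, and is $O(\rho^{-2})$ times a difference of radial weights. Hence $|V-V*\omega|\le C\mathsf e$ and $|\Delta_\zeta(V*\omega)|\le C\mathsf e/\rho^2$. By the maximum principle, $V*\omega$ is within $C\mathsf e$ of a harmonic function. Finally, $\log|E|$ is linear.
\end{proof}

\begin{proposition}\label{p:quad}
There are complex numbers $f_y$ and $a_y=O(1/n)$, for $y\in n\fU$, such that $z\mapsto f_{nz}$ converges to $f$ in $C^1(\fU)$ and
\[
S(y+y')-S(y)=\log|E(y')|+\Re\big(a_y\zeta(y')^2\big)+O(\log n),\qquad |y'|\le n^{5/9}.
\]
Here $E$ and $\zeta$ are formed with $f_y$.
\end{proposition}

\begin{proof}
Let $\epsilon(\rho)=(\rho^2/n)(\rho/n)^{1/4}$. We construct real quadratic polynomials $Q_\rho$ with
\[
|S-Q_\rho|\le\epsilon(\rho)\quad\text{on }B_\rho(y),\qquad \rho=\delta n,\ \eta\delta n,\ \eta^2\delta n,\dots,
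\]
where $\eta$ and then $\delta$ are small constants. For $\rho=\delta n$ and large $n$, Proposition \ref{p:lim} lets us take the Taylor polynomial of $ns^*(\cdot/n)$ at $y$, plus a constant.

Suppose that $Q_\rho$ has been constructed, with Hessian $O(1/n)$ and gradient at $y$ near $\nabla s^*(y/n)$. Choose $E$ so that $\nabla\log|E|=\nabla Q_\rho(y)$. Proposition \ref{p:harm} applies with $k=C\rho^2/n$. It gives a harmonic function $g$ of $\zeta$ with
\[
|S-g|\le\mathsf e:=C\log n+C(\rho^2/n)(\rho/n)^{1/3}\quad\text{on }B_{c\rho}(y).
\]
The function $g-Q_\rho$ has constant Laplacian and is bounded by $\epsilon(\rho)+\mathsf e$. So its derivatives of order $i\le3$ are $O((\epsilon(\rho)+\mathsf e)\rho^{-i})$ on a smaller disc. Let $Q_{\eta\rho}$ be the quadratic Taylor polynomial of $g$ at $y$. Then
\[
|S-Q_{\eta\rho}|\le C\eta^3\epsilon(\rho)+C\mathsf e\le\eta^{9/4}\epsilon(\rho)=\epsilon(\eta\rho)\quad\text{on }B_{\eta\rho}(y),
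\]
as long as $\epsilon(\rho)$ exceeds a large multiple of $\log n$. Over all steps, the gradient changes by $O(\delta^{5/4})$ and the Hessian by $O(\delta^{1/4}/n)$, so the induction continues.

We stop with a polynomial $Q$ such that $|S-Q|\le C\log n$ on a disc of radius at least $\rho_*=n^{5/9}$. It is harmonic for a slope whose gradient $\nabla\log|E|$ is within $O(\log n/\rho_*)$ of $\nabla Q(y)$.

Let $\tilde S$ be the convolution of $S$ with a smooth even mollifier supported in $B_{\rho_*}$. At $y$, we have $\nabla\tilde S=\nabla Q+O(\log n/\rho_*)$ and $\nabla^2\tilde S=\nabla^2Q+o(1/n)$. Since $\delta$ is arbitrary, $(\nabla\tilde S)(nz)$ converges to $\nabla s^*$ in $C^1$. Define $f_y$ by $\nabla\log|E_{f_y}|=\nabla\tilde S(y)$. Passing to this slope changes $Q$ by $O(\log n)$ on $B_{\rho_*}(y)$, which gives the stated form.
\end{proof}

\section{Conditional Local Statistics}\label{s:loc}

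In this section we show that, to precision $o(1/n)$, the variable $\tau$ responds to distant conditioning like a linear combination of two lozenge indicators.

Fix $y_0\in n\fU$ and an integer $n^{0.1}\le r\le n^{0.52}$. Let $\cF_r$ be generated by all heights except those strictly inside the square of side $4r$ centered at $y_0$. Given $\cF_r$, the lozenges contained in the square form a uniform tiling of a region. Denote its kernels by $G^r$ and $m^r$. With $v=f_{y_0}/(1+f_{y_0})$, put
\[
\mathcal DF=F(y_0+e_1+e_2)-(1-2\Re v)F(y_0+e_2)-|v|^2F(y_0).
\]
Since $v(1-v)=(1-2\Re v)v+|v|^2$, we have $\mathcal DE_{f_{y_0}}=0$.

\begin{proposition}\label{p:loc}
Outside an event in $\cF_r$ of probability at most $n^{-10}$, the following hold uniformly.

\textup{(i)} $G^r(y,y')=G_{f_{y_0}}(y-y')+o(1)$ for $y,y'$ within a bounded distance of $y_0$.

\textup{(ii)} $\mathcal DG^r(\cdot,y_0)$ is within $Cn^{0.01}/(r\min\{r,\sqrt n\})$ of a deterministic number.
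\end{proposition}

\begin{proof}
Translate so that $y_0=0$, and write $f=f_{y_0}$, $q=a_{y_0}\zeta^2$, $\Gamma=Ee^q$ and $d=1+|y-y'|$. For a kernel $T$, the notation $T\preceq t$ means $|T(y,y')|\le Ct\,|\Gamma(y)/\Gamma(y')|$.

Completing a configuration by the lozenges outside the square shows that $\bE m^r\le m$. By \eqref{e:gauge}, Proposition \ref{p:quad} and Markov's inequality, $G^r\preceq n^C$ on $B_r\times B_r$ outside an event of probability $n^{-10}$. Fix a conditioning for which this holds, write $G=G^r$, and put
\[
M(\rho)=\max_{y,y'\in B_\rho}d\,|G(y,y')|\,|\Gamma(y')/\Gamma(y)| .
\]
Thus $M(r)\le n^C$. The main task is to reduce this to a small power of $n$ on a slightly smaller disc.

\emph{Step 1: an approximate inverse.}
Let $g=\ri E/\pi\zeta$, with $g(0)=0$, and let $R=G_f-\Re g$. Define
\[
\hat G(y,y')=\Re\big(g(y-y')e^{q(y)-q(y')}\big)+R(y-y')\,\big|e^{q(y)-q(y')}\big| .
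\]
By Lemma \ref{l:poly}(i), the first term is $\preceq d^{-1}$ and the second is $\preceq d^{-2}$. We claim that on $B_r\times B_r$
\begin{equation}\label{e:param}
K\hat G-I\preceq n^{-0.44}d^{-2},\qquad \hat GK-I\preceq n^{-0.44}d^{-2}.
\end{equation}
The operator $K$ annihilates $E$ and $\zeta E$. So for holomorphic $A$, the quantity $K(E\cdot A(\zeta))$ is bounded by $C|E|$ times the local maximum of $|A''|$. In particular $Kg=O(|E|d^{-3})$. With $\nu=n^{-0.48}$, we have $q'=O(\nu)$ and $q''=O(\nu^2)$ on $B_r$. Treating the exponential factors as constants when applying $K$ therefore costs $\nu d^{-2}+\nu^2d^{-1}$. What remains, apart from $I$, is $\Re((e^\Delta-|e^\Delta|)Kg)$ with $\Delta=q(y)-q(y')$. This is $\preceq\nu d^{-2}$, because $|\Im\Delta|\le C\nu d$. Since $\nu^2d\le Cn^{-0.44}$, the first bound follows. The second follows by reflection.

\emph{Step 2: Cauchy's formula.}
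Let $\varepsilon=1/400$, $rn^{-\varepsilon}\le\rho\le r$ and $M=M(\rho)$. For $F$ supported in $B_\rho$,
\begin{equation}\label{e:rep}
F=\hat G(KF)-(\hat GK-I)F .
\end{equation}
Apply this to $F=G(\cdot,y')\one_{B_{0.9\rho}}$, with $y'\in B_{0.8\rho}$. Here $KF$ is $\delta_{y'}$ plus terms on the circle of radius $0.9\rho$. Those terms are $\preceq M/\rho$, and as functions of $y'$ they solve the transposed homogeneous equation. Apply the transposed formula to them on $B_{0.7\rho}$. For $y,y'\in B_{0.6\rho}$, \eqref{e:param} then gives
\begin{equation}\label{e:two}
G(y,y')-\hat G(y,y')-\sum_{y_1,y_2}\hat G(y,y_1)T(y_1,y_2)\hat G(y_2,y')\ \preceq\ n^{-0.4}M/d .
\end{equation}
Here $y_1$ and $y_2$ run over $O(\rho)$ points near the two circles, and $T\preceq M/\rho$ is real. Replacing $\hat G$ by its first term, with an error $\preceq M/\rho^2$, we may write the double sum as
\begin{equation}\label{e:AB}
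\frac M\rho\,\Re\left[\frac{\Gamma(y)}{\Gamma(y')}A(z,z')+\frac{\Gamma(y)}{\overline{\Gamma(y')}}B(z,z')\right],\qquad z=\frac y\rho,\quad z'=\frac{y'}\rho .
\end{equation}
The functions $A$ and $B$ are bounded by $C$ on $B_{0.6}\times B_{0.6}$. The first is holomorphic in $(\zeta(z),\zeta(z'))$, and the second in $(\zeta(z),\overline{\zeta(z')})$.

\emph{Step 3: contraction.}
We claim that for every $\eta>0$ and all large $n$,
\begin{equation}\label{e:contr}
M(\rho/2)\le\max\{\eta M(\rho),\,n^{2\varepsilon}\}.
\end{equation}
Suppose that this fails along a sequence. Then $M>n^{2\varepsilon}$. Passing to a subsequence, $f$ converges, and $A,B$ converge locally uniformly.

Take $j,k\in\{0,2\}$ and smooth $\chi,\chi'$ with disjoint supports in $B_{0.6}$. Put
\[
L=\rho^{-1}\sum_y\chi(y/\rho)\one_j(y),\qquad L'=\rho^{-1}\sum_y\chi'(y/\rho)\one_k(y).
\]
By \eqref{e:H} and summation by parts, these are, up to constants, combinations of $O(\rho^2)$ heights with coefficients $O(\rho^{-2})$. Proposition \ref{p:cov}, applied in the square, bounds their conditional variances by $C(r/\rho)^2=o(M^2)$.

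We also compute their conditional covariance from \eqref{e:kast}, \eqref{e:two} and \eqref{e:AB}. The term $\hat G\preceq1/\rho$ is negligible. A unit horizontal step multiplies $\Gamma/\bar\Gamma$ by $f/\bar f+o(1)$, and $f/\bar f\neq1$. So all terms containing a factor $(\Gamma/\bar\Gamma)^{\pm1}$ at $y$ or at $y'$ average to zero. Dividing by $M^2$, we find that the limits satisfy
\[
\iint\chi(z)\chi'(z')\Re\Big[E(e_j)E(e_k)A(z,z')A(z',z)+E(e_j)\overline{E(e_k)}\,B(z,z')\overline{B(z',z)}\Big]\rd z\,\rd z'=0 .
\]
The numbers $E(e_0)=1$ and $E(e_2)=v$ span $\mathbb C$ over $\bR$. Hence $A(z,z')A(z',z)=0$ and $B(z,z')\overline{B(z',z)}=0$. By analyticity, $A=B=0$ in the limit. Now \eqref{e:two} gives $M(\rho/2)\le C+o(M)$, a contradiction.

\emph{Step 4: conclusion.}
Iterate \eqref{e:contr} about $\varepsilon\log_2n$ times, with $\eta$ small enough to overcome $M(r)\le n^C$. We get $M(\rho)\le n^{2\varepsilon}$ for $\rho=rn^{-\varepsilon}$. Then \eqref{e:two} gives (i).

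For (ii), let $G'$ come from another conditioning outside the exceptional event. Put $F=G(\cdot,0)-G'(\cdot,0)$, so that $KF=0$ on $B_\rho$, and let $M_0=\max_{B_\rho}|F/\Gamma|$. Outside $B_{\rho/2}$ we have $|F/\Gamma|\le Cn^{2\varepsilon}/\rho$. Inside it, \eqref{e:rep} gives $|F/\Gamma|\le Cn^{2\varepsilon}/\rho+o(M_0)$. Hence $M_0\le Cn^{2\varepsilon}/\rho$.

On the disc of radius $\ell=\min\{\rho,\sqrt n\}$ we have $|\Gamma|\le C|E|$. By \eqref{e:cauchy} and Lemma \ref{l:poly}(i), there is a complex number $\gamma$ with $F(y)=\Re(\gamma E(y))+O(M_0/\ell)$ for $|y|\le3$. Since $\mathcal DE=0$, we conclude that $|\mathcal DF|\le Cn^{2\varepsilon}/(\rho\ell)$. This proves (ii), as $4\varepsilon=0.01$.
\end{proof}

With $v_y=f_y/(1+f_y)$, define
\[
Y(y)=\tau(y+e_2)-(1-2\Re v_y)\one_2(y)+|v_y|^2\one_0(y).
\]

\begin{corollary}\label{c:BG}
With probability at least $1-n^{-7}$, no interval of $n^{0.2}$ free vertices meets $n\fU$. For $n^{0.3}\le r\le n^{0.52}$ there are numbers $c_r$ such that, uniformly in $y_0$,
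\[
\bE\Big|\bE[\tau(y_0+e_2)\mid\cF_r]-\frac{\beta(y_0/n)}\pi\Big|\to0,\qquad
\bE\big|\bE[Y(y_0)\mid\cF_r]-c_r\big|\le\frac{Cn^{0.01}}{r\min\{r,\sqrt n\}} .
\]
\end{corollary}

\begin{proof}
The row just above a free interval contains no lozenge of type $0$. Along a given interval of length $n^{0.2}$, place $cn^{0.1}$ disjoint squares of side about $4n^{0.1}$. Their tilings are independent given the heights outside them. By Proposition \ref{p:loc}(i) and \eqref{e:Gf}, each has such a lozenge at its center with conditional probability at least $c$, outside an event of probability $n^{-10}$. A union bound gives the first claim.

When there is no long free interval, $y_0+e_2$ is not stuck in the square, and its value of $\tau$ is the same in the square and in the polygon. Always $\tau\le Cn$. So by Lemma \ref{l:tau} and \eqref{e:mu}, $\bE[\tau(y_0+e_2)\mid\cF_r]$ equals $G^r(y_0+e_1+e_2,y_0)$ up to $O(n^{-6})$ in $L^1$. By \eqref{e:kast}, $\bE[Y(y_0)\mid\cF_r]$ equals $\mathcal DG^r(\cdot,y_0)$ to the same accuracy. Now apply Proposition \ref{p:loc} and \eqref{e:Gf}.
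\end{proof}

\section{Identification as Gaussian Free Field}\label{s:GFF}

In this section we prove Theorem \ref{t:main}. Fix a real $\varphi\in C_c^\infty(\Omega)$ and $\theta\in\bR$, and put
\[
L_n=n^{-2}\sum_y\varphi(y/n)\big(H(y)-\bE H(y)\big),\qquad \Phi=e^{\ri\theta L_n},\qquad \psi_n(\theta)=\bE\Phi,\qquad u_n(y)=\bE\big[(H(y)-\bE H(y))\Phi\big].
\]
Covariances with $\Phi$ are taken without complex conjugation.

\emph{The boundary condition.}
The functions $Cn^{-2}\sum_yH(y)\pm\Re\Phi$ and $Cn^{-2}\sum_yH(y)\pm\Im\Phi$ are increasing. By FKG and Proposition \ref{p:cov}, $|u_n(y)|\le C\kappa(y)$. The probabilities of lozenges of type $j$ converge weakly to $p_j$, by Theorem \ref{t:CKP}(i). By concavity of the square root, every weak-$*$ limit of $\kappa(nz)$ is at most $\sqrt{\min_jp_j}$.

Pass to a subsequence along which $\psi_n(\theta)\to\psi$ and $u_n(nz)\to u(z)$ weak-$*$. Then
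\begin{equation}\label{e:bc}
|u|\le C\sqrt{\min\nolimits_jp_j}\qquad\text{almost everywhere.}
\end{equation}

\emph{Replacing $\tau$ by lozenge indicators.}
Fix $y\in n\fU$. Let $\Phi_i$ and $Y_i$ be the conditional expectations of $\Phi$ and $Y(y)$ given $\cF_{r_i}$, for squares about $y$ with $r_1\approx n^{0.3}$ and $r_2\approx n^{0.52}$. Given $\cF_r$, only $O(r^2)$ heights vary, each by $O(r)$. Hence $|\Phi-\Phi_i|\le Cr_i^3/n^2$. By Corollary \ref{c:BG},
\begin{align*}
\cov(Y(y),\Phi)&=\bE[Y(y)(\Phi-\Phi_1)]+\bE[(Y_1-c_{r_1})(\Phi_1-\Phi_2)]+\bE[(Y_2-c_{r_2})(\Phi_2-\bE\Phi)]\\
&=O(n^{-1.1})+O(n^{-0.59}n^{-0.44})+O(n^{-1.01})=o(1/n).
\end{align*}
By \eqref{e:H}, this says that
\begin{equation}\label{e:clos}
\cov(\tau(y+e_2),\Phi)=|v_y|^2\big(u_n(y+\iota)-u_n(y)\big)-(1-2\Re v_y)\big(u_n(y+e_2)-u_n(y+\iota)\big)+o(1/n).
\end{equation}
Replacing $\Phi$ by $\Phi_1$ in the same way gives $\bE[\tau(y)\Phi]=\psi\beta(y/n)/\pi+o(1)$.

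\emph{The equation.}
Let $\chi\in C_c^\infty(\fU)$. By Corollary \ref{c:BG}, we may ignore the event that a free interval of length $n^{0.2}$ meets $n\fU$, and in particular we may ignore stuck vertices. By the first identity in \eqref{e:run}, the variable $\alpha(y)+\tau(y+\iota)-\tau(y)$ is $\alpha(y)$ minus its conditional mean given the other rows.

Raising the vertex $y$ of a run changes $\Phi$ by $\ri\theta n^{-2}\varphi(y/n)\Phi+O(n^{-3})$, where $\Phi$ may be evaluated at any state of that run. Write $\Phi$ as a combination of the indicators $\one_{J\ge i}$ and use the remaining identities in \eqref{e:run}. Since $\chi(\cdot/n)$ varies by $o(1)$ along a run,
\[
\sum_y\chi(y/n)\cov\big(\alpha(y)+\tau(y+\iota)-\tau(y),\Phi\big)
=-\frac{\ri\theta}{n^2}\sum_y\chi(y/n)\varphi(y/n)\,\bE[\tau(y)\Phi]+o(1).
\]
On the left, $\alpha$ is the discrete derivative $\del_t(\del_t+\del_x)$ of $H$. Sum by parts, insert \eqref{e:clos}, and sum by parts again. The errors contribute $n^2\cdot O(1/n)\cdot o(1/n)=o(1)$. Since $v_{nz}\to v=a-\ri\beta$ in $C^1$, the limit is
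\[
\int u\Big[\chi_{tt}+\chi_{tx}+\del_x(|v|^2\chi_x)-\del_t\big((1-2a)\chi_x\big)\Big]=-\frac{\ri\theta\psi}\pi\int\chi\varphi\beta .
\]
By \eqref{e:L}, this is the weak form of $-\cL u=\ri\theta\psi\varphi/\pi$. Every point of $\Omega$ lies in some disc $\fU$, so the equation holds throughout $\Omega$, and $u$ is smooth there. By \eqref{e:bc} and Theorem \ref{t:shape}, $u$ tends to zero at $\del\Omega$. The maximum principle gives
\[
u=\frac{\ri\theta\psi}\pi\,\cG\varphi .
\]

\emph{The limit law.}
We have $\psi_n'(\theta)=\ri n^{-2}\sum_y\varphi(y/n)u_n(y)$. Since the subsequence was arbitrary,
\[
\psi_n'(\theta)+\frac\theta\pi\Big(\int\varphi\,\cG\varphi\Big)\psi_n(\theta)\longrightarrow0
\]
for every $\theta$, and boundedly on compact sets. As $\psi_n(0)=1$, it follows that $\sqrt\pi L_n$ converges in law to a centered Gaussian variable of variance $\int\varphi\,\cG\varphi$. By linearity in $\varphi$, joint laws converge too.

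Finally, Proposition \ref{p:cov} gives, for any real coefficients $g_y$,
\[
\var\Big(n^{-2}\sum_yg_yH(y)\Big)\le Cn^{-2}\sum_yg_y^2\,\kappa(y).
\]
This lets us replace the sum $L_n$ by the integral of $\varphi$ against the interpolated height function. Weak limits of $\kappa(nz)$ vanish outside $\Omega$, so it also lets us approximate any smooth test function on $\bR^2$, in $L^2(\Omega)$, by elements of $C_c^\infty(\Omega)$. Applied to plane waves, it bounds the second moment of the Sobolev norm of order $-s$ for every $s>1$. The fields have a common compact support, so they are tight in each of these spaces. This completes the proof of Theorem \ref{t:main}. \qed

\begin{thebibliography}{99}\small
\bibitem{Agg} A. Aggarwal, Universality for lozenge tiling local statistics, \emph{Ann. of Math.} 198 (2023).
\bibitem{ADPZ} K. Astala, E. Duse, I. Prause and X. Zhong, Dimer models and conformal structures, \emph{Comm. Pure Appl. Math.} (2026); arXiv:2004.02599.
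\bibitem{BLR} N. Berestycki, B. Laslier and G. Ray, Dimers and imaginary geometry, \emph{Ann. Probab.} 48 (2020).
\bibitem{BNR} T. Berggren, M. Nicoletti and M. Russkikh, Perfect t-embeddings and lozenge tilings, arXiv:2408.05441.
\bibitem{BGG} G. Borot, V. Gorin and A. Guionnet, Macroscopic asymptotics in discrete beta-ensembles and random tilings, arXiv:2601.16377.
\bibitem{BG} A. Bufetov and V. Gorin, Fluctuations of particle systems determined by Schur generating functions, \emph{Adv. Math.} 338 (2018).
\bibitem{CMT} P. Caputo, F. Martinelli and F. L. Toninelli, Mixing times of monotone surfaces and SOS interfaces: a mean curvature approach, \emph{Comm. Math. Phys.} 311 (2012).
\bibitem{CLR} D. Chelkak, B. Laslier and M. Russkikh, Dimer model and holomorphic functions on t-embeddings of planar graphs, \emph{Proc. Lond. Math. Soc.} 126 (2023).
\bibitem{CKP} H. Cohn, R. Kenyon and J. Propp, A variational principle for domino tilings, \emph{J. Amer. Math. Soc.} 14 (2001).
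\bibitem{DS} D. De Silva and O. Savin, Minimizers of convex functionals arising in random surfaces, \emph{Duke Math. J.} 151 (2010).
\bibitem{FKG} C. M. Fortuin, P. W. Kasteleyn and J. Ginibre, Correlation inequalities on some partially ordered sets, \emph{Comm. Math. Phys.} 22 (1971).
\bibitem{Gar} J. B. Garnett, \emph{Bounded Analytic Functions}, Academic Press, 1981.
\bibitem{Gor} V. Gorin, \emph{Lectures on Random Lozenge Tilings}, Cambridge University Press, 2021.
\bibitem{H20} J. Huang, Height fluctuations of random lozenge tilings through nonintersecting random walks, arXiv:2011.01751.
\bibitem{H26} J. Huang, Height fluctuation for lozenge tilings of polygons, arXiv:2609.04789.
\bibitem{Kas} P. W. Kasteleyn, The statistics of dimers on a lattice, \emph{Physica} 27 (1961).
\bibitem{Ken97} R. Kenyon, Local statistics of lattice dimers, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 33 (1997).
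\bibitem{Ken02} R. Kenyon, The Laplacian and Dirac operators on critical planar graphs, \emph{Invent. Math.} 150 (2002).
\bibitem{Ken08} R. Kenyon, Height fluctuations in the honeycomb dimer model, \emph{Comm. Math. Phys.} 281 (2008).
\bibitem{KO} R. Kenyon and A. Okounkov, Limit shapes and the complex Burgers equation, \emph{Acta Math.} 199 (2007).
\bibitem{KL} C. Kipnis and C. Landim, \emph{Scaling Limits of Interacting Particle Systems}, Springer, 1999.
\bibitem{Kuo} E. H. Kuo, Applications of graphical condensation for enumerating matchings and tilings, \emph{Theoret. Comput. Sci.} 319 (2004).
\bibitem{LT} B. Laslier and F. L. Toninelli, Hydrodynamic limit equation for a lozenge tiling Glauber dynamics, arXiv:1607.03751; Lozenge tiling dynamics and convergence to the hydrodynamic equation, arXiv:1701.05100.
\bibitem{LRS} M. Luby, D. Randall and A. Sinclair, Markov chain algorithms for planar lattice structures, \emph{SIAM J. Comput.} 31 (2001).
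\bibitem{New} C. M. Newman, Normal fluctuations and the FKG inequalities, \emph{Comm. Math. Phys.} 74 (1980).
\bibitem{Pet} L. Petrov, Asymptotics of uniformly random lozenge tilings of polygons. Gaussian free field, \emph{Ann. Probab.} 43 (2015).
\bibitem{Sav} O. Savin, Small perturbation solutions for elliptic equations, \emph{Comm. Partial Differential Equations} 32 (2007).
\bibitem{TF} H. N. V. Temperley and M. E. Fisher, Dimer problem in statistical mechanics: an exact result, \emph{Philos. Mag.} 6 (1961).
\bibitem{Wil} D. B. Wilson, Mixing times of lozenge tiling and card shuffling Markov chains, \emph{Ann. Appl. Probab.} 14 (2004).
\end{thebibliography}
\end{document}
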